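\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathcal C_\infty}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dd}{\mathrm d}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Limit law for the chemical distance]{Limit law for the chemical distance\\in long-range percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Long-range percolation on $\Z^d$ or $\R^d$ joins points at distance $r$ at a rate asymptotic to $\beta r^{-s}$. For $s\in(d,2d)$ we find the limit law of the chemical distance $D(0,x)$ as $|x|\to\infty$. With $\Delta:=1/\log_2(2d/s)$, the fluctuations have order $(\log|x|)^{\Delta-1}$ and a Gumbel distribution. They are centered within $O((\log|x|)^{\Delta-1}\log\log|x|)$ of $\phi(|x|)(\log|x|)^\Delta$, where $\phi$ is log-log-periodic and continuously differentiable. On $\Z^d$ this holds for every $\beta$ at which the model percolates, with or without nearest-neighbor edges. In particular, the exceptional set of $\beta$ in a theorem of Biskup and Krieger is empty, and the second-order expansion conjectured by Biskup and Lin holds only in a corrected form. We also prove an almost sure shape theorem for intrinsic balls. The proofs rest on an asymptotically exact convolution equation for the volume of these balls.
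\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model and main results}
A sparse random family of long edges can shrink the distances in Euclidean space drastically. In long-range percolation with a decay exponent between $d$ and $2d$, the graph distance between two points is only a power of the logarithm of their separation. Its leading order has been studied by Biskup~\cite{B1,B2}, Biskup and Lin~\cite{BL}, and Biskup and Krieger~\cite{BK}. The subject of this paper is what happens beyond the leading order.

Fix $d\ge1$, $s\in(d,2d)$, $\beta>0$ and a norm $|\cdot|$ on $\R^d$, and put
\[
\gamma:=\frac s{2d},\qquad \Delta:=\frac1{\log_2(1/\gamma)}.
\]
We work with two models. The \emph{lattice model} is specified by an even function $J\colon\Z^d\smallsetminus\{0\}\to[0,\infty]$ such that $|x|^sJ(x)\to1$ as $|x|\to\infty$. We take $J$ to be either finite everywhere or infinite at all nearest neighbors of the origin. Distinct $x,y\in\Z^d$ are joined by an edge, independently, with probability $1-e^{-\beta J(x-y)}$, and $D$ is the graph distance. Our only further assumption is that the graph percolates. Its infinite cluster $\CC$ is then a.s.\ unique~\cite{GKN}, and we write $\theta:=P(0\in\CC)>0$.

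In the \emph{continuum model} of~\cite{BL}, the edges form a Poisson process of unordered pairs $\{x,y\}\subset\R^d$ with intensity $\beta|x-y|^{-s}\dd x\,\dd y$. A path consists of edges, each of cost one, and straight segments, each of cost equal to its length. The distance $D(x,y)$ is the least cost of a path from $x$ to $y$. Here we set $\CC:=\R^d$ and $\theta:=1$.

For the continuum model, \cite[Theorem~1.2]{BL} states that $D(0,rx)/(\phi(r)(\log r)^\Delta)\to1$ in probability, where $\phi$ is continuous and $\phi(r^\gamma)=\phi(r)$. For the lattice model with all nearest-neighbor edges, \cite[Theorem~1.1]{BK} gives the same asymptotic for most points of a large ball, provided $\beta$ avoids an at most countable set. Our main result is:

\begin{theorem}\label{thm-1}
In either model there are a continuously differentiable $\phi\colon(1,\infty)\to(0,\infty)$ and a deterministic $m\colon(1,\infty)\to\N$ such that, with
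\[
L(r):=\phi(r)(\log r)^\Delta\quad\text{and}\quad\sigma(r):=rL'(r),
\]
the following holds.
\begin{enumerate}
\item We have $\phi(r^\gamma)=\phi(r)$, and $t\mapsto L(e^t)$ is convex. Moreover, $\sigma(r)=\psi(r)(\log r)^{\Delta-1}$ for a positive continuous $\psi$ with $\psi(r^\gamma)=\psi(r)$.
\item As $r\to\infty$, the ratio $(m(r)-L(r))/\sigma(r)$ tends to $+\infty$ and is $O(\log\log r)$.
\item If $r\to\infty$ and $|x|/r\to a\in(0,\infty)$, then for every $t\in\R$,
\begin{equation}\label{E:gumbel}
P\bigl(D(0,x)\le m(r)+t\sigma(r)\,\big|\,0,x\in\CC\bigr)\longrightarrow1-\exp\bigl\{-(e^t/a)^s\bigr\}.
\end{equation}
\item For each $r>1$, the value $\phi(r)$ is continuous in $\beta$ on $\{\beta\colon\theta>0\}$.
\end{enumerate}
\end{theorem}

Taking $r:=|x|$, we get the leading order together with an error bound:

\begin{corollary}\label{cor-1}
In either model there is $C<\infty$ such that
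\[
\lim_{|x|\to\infty}P\Bigl(0\le D(0,x)-\phi(|x|)(\log|x|)^\Delta\le C(\log|x|)^{\Delta-1}\log\log|x|\,\Big|\,0,x\in\CC\Bigr)=1.
\]
\end{corollary}

The centering $m$ is read off from the growth of the balls $B_n:=\{x\colon D(0,x)\le n\}$. Let $\vol$ and $\dd x$ denote the counting measure on $\Z^d$ or the Lebesgue measure on $\R^d$. Define $R_n$ by
\begin{equation}\label{E:Rn}
E\vol(B_n)=\theta^2\kappa_0R_n^d,\qquad\text{where}\quad\kappa_0:=\int_{\R^d}\bigl(1-e^{-|x|^{-s}}\bigr)\dd x.
\end{equation}
We will show that $m(r):=\min\{n\in\N\colon R_n\ge r\}$ works in Theorem~\ref{thm-1}. The balls themselves obey:

\begin{theorem}\label{thm-2}
In either model, almost surely on $\{0\in\CC\}$, we have $\vol(B_n)/E\vol(B_n)\to1/\theta$ and, for all bounded continuous $g\colon\R^d\to\R$,
\[
\frac1{R_n^d}\int_{B_n}g(x/R_n)\,\dd x\ \underset{n\to\infty}\longrightarrow\ \theta\int_{\R^d}g(x)\bigl(1-e^{-|x|^{-s}}\bigr)\dd x .
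\]
\end{theorem}

\subsection{Remarks and open questions}
In \cite[Conjecture~1.5]{BL} it is proposed that $(D(0,rx)-L(r))/(\log r)^{\Delta-1}$ is asymptotic in probability to $\psi(r)\log|x|$ for some log-log-periodic $\psi$. Theorem~\ref{thm-1} says instead that
\[
\frac{D(0,rx)-m(r)}{\psi(r)(\log r)^{\Delta-1}}\ \overset{\rm law}\longrightarrow\ \log|x|+\frac1s\log\xi,
\]
where $\xi$ is exponential with mean one. The predicted dependence on $x$ is thus correct, and $\psi$ is determined by $\phi$. The conjecture itself is false for two reasons: there is a random term of the same order, and there is a deterministic term $m(r)-L(r)$ of larger order.

Corollary~\ref{cor-1} and Theorem~\ref{thm-1}(4) show that the exceptional set in \cite[Theorem~1.1]{BK} is empty and that no averaging over $x$ is needed. Section~2 of~\cite{BK} also asks for an extension to all percolating models and for a shape theorem, both of which are supplied above. Note that the limit shape is a density profile rather than a set. By \cite[Theorem~1.2]{BK}, a rescaled $\phi$ tends to a function with cusps as $\beta\to\infty$; we see that there are no cusps at any finite $\beta$.

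We have not determined the exact size of $m(r)-L(r)$. If $t\mapsto L(e^t)$ has a positive continuous second derivative, which we cannot prove, then Laplace's method applied to \eqref{E:conv} below suggests:

\begin{conjecture}
As $r\to\infty$, we have $m(r)-L(r)\sim(4d-2s)^{-1}\sigma(r)\log\log r$.
\end{conjecture}

We also leave open whether $\phi$ is non-constant for every $\beta$. For the lattice model with nearest-neighbor edges this is known when $\beta$ is large~\cite{BK}.

\subsection{Earlier work and connections}
With all nearest-neighbor edges present, the chemical distance is bounded for $s<d$~\cite{BKPS}, almost logarithmic for $s=d$~\cite{CGS}, a fractional power of $|x|$ for $s=2d$~\cite{DS,Ba}, and linear for $s>2d$~\cite{Be2}. For $d<s<2d$, the exponent $\Delta$ was found in~\cite{B1} for all percolating models and in~\cite{B2} for the diameter. The sharper results of~\cite{BL,BK} come from a subadditive inequality for the distance and carry no rate of convergence. A first-passage version of the problem is treated in~\cite{CD}.

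Several of our ingredients have predecessors. The first-moment recursion in Lemma~\ref{lem-F} is due to Trapman~\cite{T}; see also~\cite{B2}. Lemma~\ref{lem-growth} is a version of the dyadic construction of~\cite{B1}. Restricting paths to gain independence, and passing to the limit along dyadic scales, are ideas from~\cite{BL}. Hallatschek and Fisher~\cite{HF} derived heuristically, up to constants, a convolution equation much like \eqref{E:conv} for a spreading model in continuous time. Obtaining the law of a distance from a Poisson number of links between two growing balls is familiar from small-world networks~\cite{BR}. Our proofs do not use the theorems of~\cite{BL,BK}.

\subsection{Outline}
Section~\ref{sec2} constructs a concave function $F$ with $\log\vol(B_n)\sim F(n)$. This is enough to show, in Section~\ref{sec3}, that a typical point of $B_n$ is reached through exactly one long edge. The outcome is a closed equation for the volumes. It is a contraction, and so the volumes are asymptotically deterministic. Section~\ref{sec4} analyzes the equation, shows that $F$ is differentiable, and deduces Theorem~\ref{thm-1}.

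\section{Logarithmic volume growth}\label{sec2}

\subsection{First-moment bounds}
Both models are treated at once, with integrals, convolutions and $L^1$-norms taken with respect to $\vol$. On $\Z^d$, the cost of a path is its number of edges. On $\R^d$, an edge of length at most one is never cheaper than a segment, so we delete these edges and put $J(x):=|x|^{-s}1_{\{|x|>1\}}$. Two facts hold in both models:
\begin{itemize}
\item A path of cost at most $n$ with no edge longer than $r\ge1$ stays within distance $nr$ of its starting point.
\item If $A,A'$ are disjoint and $\Pi\subset A\times A'$, then the probability that no pair in $\Pi$ is an edge equals $\exp\{-\beta\int_\Pi J(u-v)\,\dd u\,\dd v\}$.
\end{itemize}
Let $p:=1-e^{-\beta J}$ on $\Z^d$ and $p:=\beta J$ on $\R^d$. The function $p_r:=p\,1_{\{|\cdot|>r\}}$ satisfies
\begin{equation}\label{E:pr}
\|p_r\|_\infty\le Cr^{-s},\qquad\|p_r\|_1\le Cr^{d-s},\qquad r\ge1.
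\end{equation}
Here and below, $c,C$ are positive constants that may change from line to line, and $n,k,l$ are non-negative integers. We abbreviate
\[
\rho:=d/s\in(\tfrac12,1),\qquad\alpha:=1/\Delta\in(0,1),\qquad\text{so that}\quad2\rho=1/\gamma=2^\alpha,
\]
and set $\Lambda_r:=\{x\colon|x|\le r\}$ and
\[
N_n:=\max\{1,\vol(B_n)\},\qquad V_n:=EN_n,\qquad f(n):=\log V_n.
\]

Summing over paths with distinct edges (on $\R^d$, by the Mecke formula~\cite{LP}) gives
\[
E\int e^{-\lambda D(0,x)}\dd x\le\sum_{k\ge0}\bigl(\|p\|_1e^{-\lambda}\bigr)^k\Bigl(\int e^{-\lambda|z|}\dd z\Bigr)^{k+1},
\]
which is finite for large $\lambda$. Hence $f(n)\le C(n+1)$. The same count shows that a.s.\ only finitely many edges can be reached at bounded cost. So geodesics, i.e., paths of least cost, exist.

\begin{lemma}\label{lem-BK}
Let $\tau_k(x):=P(D(0,x)\le k)$ and $r,i\ge1$. The probability that some geodesic from $0$ to $x$ has cost at most $n$ and contains at least $i$ edges longer than $r$ is at most
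\[
\sum_{k_0+\dots+k_i=n}\bigl(\tau_{k_0}*p_r*\tau_{k_1}*\dots*p_r*\tau_{k_i}\bigr)(x).
\]
\end{lemma}

\begin{proof}
Removing $i$ such edges leaves $i+1$ edge-disjoint paths of total cost at most $n-i$. Their costs, rounded up, sum to at most $n$. Sum over the positions of the removed edges, using the Mecke formula on $\R^d$. Then apply the van den Berg--Kesten inequality~\cite{vdBK,vdB}, by which increasing events occur on disjoint sets of edges with probability at most the product of their probabilities.
\end{proof}

Let $\hat f$ be the least concave majorant of $f$ on $[0,\infty)$. It is finite and non-negative, and therefore non-decreasing.

\begin{lemma}\label{lem-F}
The limit $F(t):=\lim_{j\to\infty}\gamma^j\hat f(2^jt)$ exists for $t\ge0$. It is concave and non-decreasing, $F(2t)=2\rho F(t)$, and $\hat f(t)=F(t)+o(t^\alpha)$ as $t\to\infty$. Moreover,
\begin{equation}\label{E:fhat}
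\hat f(2t)\le2\rho\hat f(t)+C\log(t+2)\quad\text{and}\quad F(t)\le\hat f(t)+C\log(t+2),
\end{equation}
with $C$ locally uniform in $\beta$.
\end{lemma}

\begin{proof}
Let $n\ge1$. If $|x|>2n$, then a path of cost at most $n$ from $0$ to $x$ has an edge longer than $|x|/(2n)$. Since $\|\tau_k\|_1\le V_k$ and $V_kV_{n-k}\le e^{2\hat f(n/2)}$, Lemma~\ref{lem-BK} and \eqref{E:pr} give
\[
\tau_n(x)\le Cn^{s+1}e^{2\hat f(n/2)}|x|^{-s}.
\]
This is trivially true for $0<|x|\le2n$ as well. Now use
\begin{equation}\label{E:min}
\int_{x\ne0}\min\{1,a|x|^{-s}\}\,\dd x\le Ca^\rho,\qquad a\ge0,
\end{equation}
to get $f(n)\le2\rho\hat f(n/2)+C\log(n+2)$. The right-hand side is concave in $n$, so it dominates $\hat f$. This is the first bound in \eqref{E:fhat}. It shows that
\[
j\mapsto\gamma^j\hat f(2^jt)+C\sum_{i\ge j}\gamma^{i+1}\log(2^it+2)
\]
is non-increasing, which gives the limit and the second bound. Concave functions that converge pointwise on $(0,\infty)$ converge uniformly on $[1,2]$, and so $\hat f(t)=F(t)+o(t^\alpha)$.
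\end{proof}

\subsection{A growth estimate}
Let $N_n^r$ be the volume of the set of points that can be reached from $0$ at cost at most $n$ by a path inside $\Lambda_r$. The next two statements do not use $\theta>0$, and their constants are locally uniform in $\beta$.

\begin{lemma}\label{lem-growth}
There are $c,C>0$ such that the following holds. Let $r\ge C$, let $a,a'>0$ satisfy $\hat r:=(aa')^{1/s}\ge4r$, and suppose that $P(N_k^r\ge a)>0$ and $P(N_l^r\ge a')\ge q>0$. Then
\[
P\bigl(N_{k+l+1}^{3\hat r}<cq\hat r^d\,\big|\,N_k^r\ge a\bigr)\le\frac{Cr^d}{q\hat r^d}.
\]
\end{lemma}

\begin{proof}
Condition on the edges inside $\Lambda_r$, and suppose that the set $A$ measured by $N_k^r$ has volume at least $a$. For $\hat r<|x|\le2\hat r$, let $A_x$ be the set of points reached from $x$ at cost at most $l$ inside $x+\Lambda_r$. Let $I_x$ be the indicator that an edge joins $A$ to $A_x$. Then $Y:=\int I_x\,\dd x\le N_{k+l+1}^{3\hat r}$.

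All distances between $A$ and $A_x$ lie in $[\hat r/2,3\hat r]$. Since $aa'=\hat r^s$, we get $EI_x\ge cq$ and thus $EY\ge cq\hat r^d$. The variables $I_x$ and $I_y$ are independent when $|x-y|>2r$, so $\operatorname{Var}Y\le Cr^dEY$. Chebyshev's inequality for the event $\{Y<\frac12EY\}$ gives the claim.
\end{proof}

\begin{corollary}\label{cor-crit}
For each $q>0$ there is $K<\infty$ such that, if $r\ge K$, $a^{2\rho}\ge Kr^d$ and $P(N_n^r\ge a)\ge2q$, then $F(n+1)\ge\log a-K$.
\end{corollary}

\begin{proof}
Starting from $(n_0,r_0,a_0):=(n,r,a)$, define
\[
n_{j+1}:=2n_j+1,\qquad r_{j+1}:=3a_j^{2/s},\qquad a_{j+1}:=cqa_j^{2\rho},
\]
with $c\le1$ from Lemma~\ref{lem-growth}. For large $K$ we have $a_{j+1}\ge2a_j$ and $\log a_j\ge(2\rho)^j(\log a-K)$. The ratio $r_j^d/a_j^{2\rho}$ is at most $1/K$ for $j=0$ and equals $3^d(cq)^{-1}a_j^{1-2\rho}$ for $j\ge1$. The sum of these ratios is thus arbitrarily small when $K$ is large. Lemma~\ref{lem-growth} and induction give $P(N_{n_j}^{r_j}\ge a_j)\ge q$ for all $j$. Hence $f(n_j)\ge\log(qa_j)$, and the claim follows from $n_j+1=2^j(n+1)$.
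\end{proof}

There is $c>0$ such that, for all large $r$ and a suitable $n=n(r)$, we have $P(N_n^r\ge cr^d)\ge\theta/2$. This is trivial on $\R^d$ and when all nearest-neighbor edges are present. For finite $J$ it follows from \cite[Corollary~3.3]{B1}, which builds on~\cite{Be1}. That result says that, for some $c>0$, the probability that $0\in\CC$ while the cluster of $0$ within the centered box of side $r$ has fewer than $cr^d$ sites tends to zero as $r\to\infty$.

Corollary~\ref{cor-crit} now shows that $F\not\equiv0$. By scaling and concavity, $F(t)\asymp t^\alpha$, the function $F$ is strictly increasing, and its one-sided derivatives obey $F'(t\pm)\asymp t^{\alpha-1}$.

\subsection{Matching lower bound}
For $\epsilon\in(0,1)$ define
\[
r_n(\epsilon):=e^{(1+\epsilon)F(n)/d},\qquad\mathcal E_n(\epsilon):=\bigl\{N_n^{r_n(\epsilon)}\ge e^{(1-\epsilon)F(n)}\bigr\}.
\]

\begin{lemma}\label{lem-dense}
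For each $\epsilon\in(0,1)$ there is $\delta>0$ such that $E(N_n-N_n^{r_n(\epsilon)})\le e^{(1-\delta)F(n)}$ for large $n$. Along any sequence of $n\to\infty$ with $f(n)\sim F(n)$, eventually $P(\mathcal E_n(\epsilon))\ge e^{-2\epsilon F(n)}$.
\end{lemma}

\begin{proof}
Write $r:=r_n(\epsilon)$. A path of cost at most $n$ that leaves $\Lambda_r$ has an edge longer than $r/n$. By Lemma~\ref{lem-BK} and $2F(n/2)=F(n)/\rho$,
\[
E(N_n-N_n^r)\le1+Cn(r/n)^{d-s}e^{2\hat f(n/2)}=\exp\bigl\{\bigl(1-\epsilon(\rho^{-1}-1)+o(1)\bigr)F(n)\bigr\}.
\]
If $f(n)\sim F(n)$, then eventually $EN_n^r\ge V_n/2$. As $N_n^r\le Cr^d$, this gives $P(N_n^r\ge V_n/4)\ge cV_n/r^d$, and the second claim follows.
\end{proof}

\begin{proposition}\label{prop-log}
We have $f(n)\sim F(n)$ and, a.s.\ on $\{0\in\CC\}$, also $\log N_n\sim F(n)$.
\end{proposition}

\begin{proof}
Call $t>0$ \emph{regular} if there are integers $n_j$ with $2^{-j}n_j\to t$ and $\gamma^jf(n_j)\to F(t)$.

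\smallskip\noindent
\textsl{STEP 1: If $F$ is not affine on any neighborhood of $t$, then $t$ is regular.} Suppose not. Then there is $\delta>0$ such that, for infinitely many $j$, we have $\gamma^jf(n)\le F(t)-\delta$ whenever $|2^{-j}n-t|\le\delta$. Replace $F$ by its chord over a short interval centered at $t$. This gives a concave $\wt F$ with $\wt F(t)<F(t)$, and with $\wt F\ge F(t)-\delta$ on that interval. For the above $j$, any $\epsilon>0$ and all $n$, Lemma~\ref{lem-F} then yields
\[
\gamma^jf(n)\le\wt F(2^{-j}n)+\epsilon(2^{-j}n)^\alpha+C_\epsilon\gamma^j.
\]
The right-hand side is concave, so the bound holds for $\hat f$ too. Evaluating at $2^jt$ and letting $j\to\infty$ and $\epsilon\downarrow0$, we get $F(t)\le\wt F(t)$, a contradiction.

\smallskip\noindent
\textsl{STEP 2: If $t<u$ are regular and $F$ is affine on $[t,u]$, then $(t+u)/2$ is regular.} Here $\rho(F(t)+F(u))=F(t+u)>F(u)$. Let $k=k_j$ and $l=l_j$ be the sequences for $t$ and $u$. By Lemma~\ref{lem-dense}, we may apply Lemma~\ref{lem-growth} with
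\[
a:=e^{(1-\epsilon)F(k)},\quad a':=e^{(1-\epsilon)F(l)},\quad r:=r_l(\epsilon),\quad q:=e^{-2\epsilon F(l)}.
\]
Indeed, $\gamma^j\log\hat r^d\to(1-\epsilon)F(t+u)$, so $r^d=o(q\hat r^d)$ if $\epsilon$ is small. We obtain $V_{k+l+1}\ge ce^{-2\epsilon F(k)}q\hat r^d$. As $\epsilon$ is arbitrary, $t+u$ is regular, and by scaling so is $(t+u)/2$.

Since $F(t)\asymp t^\alpha$, the maximal intervals on which $F$ is affine are compact subsets of $(0,\infty)$. Their endpoints are regular by Step~1, so the regular points are dense. As $f$ is monotone and $F$ is continuous, $f(n)\sim F(n)$ follows.

\smallskip\noindent
\textsl{STEP 3: Almost sure bounds.} By the Borel--Cantelli lemma, a.s.\ $N_n\le n^2V_n$ eventually. For the lower bound, fix a small $\epsilon>0$ and use Lemma~\ref{lem-growth} with $k=l=n$ and
\[
a:=e^{(1-\epsilon)F(n)},\quad a':=e^{(1-\epsilon/10)F(n)},\quad r:=r_n(\epsilon),\quad q:=e^{-\epsilon F(n)/5}.
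\]
Then $q\hat r^d\ge e^{2\rho(1-3\epsilon/4)F(n)}$ and $3\hat r\le r_{2n+1}(\epsilon)$ for large $n$. Since $F(2n+1)=2\rho F(n)+O(1)$, we get
\[
P\bigl(\mathcal E_n(\epsilon)\smallsetminus\mathcal E_{2n+1}(\epsilon)\bigr)\le e^{-(\rho-1/2)F(n)}.
\]
On the other hand, $P(\mathcal E_n(\epsilon))\ge e^{-2\epsilon F(n)}$. If $2\epsilon<\rho-1/2$, a union bound shows that $\bigcap_{j\ge0}\mathcal E_{2^jk-1}(\epsilon)$ has positive probability for every large $k$.

By ergodicity, this event a.s.\ occurs with the origin moved to some $y_k\in\Z^d$, and necessarily $y_k\in\CC$. On $\{0\in\CC\}$ we have $D(0,y_k)<\infty$, so $\log N_n\ge(1-\epsilon)F(2^jk-1)$ whenever $n\ge2^jk+D(0,y_k)$. Using all $k\in[k_0,2k_0]$ and the concavity of $F$, we get $\liminf\log N_n/F(n)\ge(1-\epsilon)(1-2/k_0)$. Now let $k_0\to\infty$ and $\epsilon\downarrow0$.
\end{proof}

\section{The convolution equation}\label{sec3}

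\subsection{Reduction to one long edge}
Let $D'$ be an independent copy of $D$, with volumes $N'_n$, and let $E'$ denote the expectation over this copy only. Define $\ell_n:=e^{F(n)/d}$ and
\begin{gather*}
W_n:=(\vol\otimes\vol)\bigl\{(u,v)\colon D(0,u)+D'(0,v)\le n-1\bigr\},\\
g_n(x):=E'\bigl[1-\exp\{-\beta W_n|x|^{-s}\}\bigr],
\end{gather*}
with $g_n(0):=1$. Thus $W_n$ measures the possible positions of a single edge that completes a path of cost at most $n$ between two distant points.

\begin{proposition}\label{prop-one}
There are $c>0$ and a deterministic sequence $\epsilon_n\to0$ such that:
\begin{enumerate}
\item For each measurable set $A$ there are random variables $Z_n\ge0$ with $EZ_n\le C\ell_n^{d-c}$, where $C$ does not depend on $A$, and
\[
\Bigl|\vol(B_n\cap A)-\int_Ag_n(x)\,\dd x\Bigr|\le\epsilon_n\int_Ag_n(x)\,\dd x+Z_n.
\]
\item $|P(D(0,x)\le n)-Eg_n(x)|\le\epsilon_n$ whenever $|x|>\ell_n^{1-c}$.
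\end{enumerate}
\end{proposition}

\begin{proof}
Let $n$ be large and write $\ell:=\ell_n$.

\smallskip\noindent
\textsl{STEP 1: Three-piece paths.} Scaling gives $2F(n/3)=F(2n/3)/\rho$, and concavity gives $F(n/3)+F(2n/3)\le F(n)/\rho$. Hence
\[
3F(n/3)\le(2\rho^{-1}-1)F(n)-(\rho^{-1}-1)\bigl(F(n)-F(2n/3)\bigr).
\]
The last difference is at least $cF(n)$, by strict monotonicity and scaling. So, for some $\eta\in(0,1)$,
\[
T:=\sum_{k_0+k_1+k_2=n}V_{k_0}V_{k_1}V_{k_2}\le(n+1)^2e^{3\hat f(n/3)}\le\ell^{2s-d-\eta}.
\]
Put $\delta:=\eta/(4s)$ and $r:=\ell^{1-\delta}$, and call an edge \emph{long} if its length exceeds $r$. By \eqref{E:pr},
\begin{equation}\label{E:three}
\|p_r\|_1^2\,T\le C\ell^{d-\eta/2},\qquad\|p_r\|_1\|p_r\|_\infty T\le C\ell^{-\eta/2},\qquad\|p_r\|_1T\le C\ell^{s-\eta/2}.
\end{equation}

\smallskip\noindent
\textsl{STEP 2: Discarding exceptional paths.} Let $\wt D$ be the distance computed without long edges. Call $x$ \emph{far} if $|x|>\ell^{1-\delta/2}$, and note that $nr=o(\ell^{1-\delta/2})$. For far $x$, let $I_x$ be the indicator that there is an edge $\{u,v\}$ with $\wt D(0,u)+\wt D(x,v)\le n-1$. If $I_x=1$, then $x\in B_n$. If $x\in B_n$ and $I_x=0$, then a geodesic to $x$ has at least two long edges. Lemma~\ref{lem-BK} and \eqref{E:three} give
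\begin{equation}\label{E:two}
\int_{\rm far}P(x\in B_n,\,I_x=0)\,\dd x\le C\ell^{d-\eta/2},\qquad\sup_{x\ \rm far}P(x\in B_n,\,I_x=0)\le C\ell^{-\eta/2}.
\end{equation}
Define $\wt W_n\le W_n$ and $\wt g_n\le g_n$ as before, but without the long edges of both copies. For a pair $(u,v)$ that contributes to $W_n-\wt W_n$, one of the two geodesics has a long edge. Cutting it there, as in Lemma~\ref{lem-BK}, gives $E(W_n-\wt W_n)\le2\|p_r\|_1T\le C\ell^{s-\eta/2}$. By \eqref{E:min} and Jensen's inequality,
\begin{equation}\label{E:gg}
E\int(g_n-\wt g_n)\,\dd x\le C\ell^{d-\rho\eta/2},\qquad\sup_{x\ \rm far}E\bigl(g_n(x)-\wt g_n(x)\bigr)\le C\ell^{-\eta/4}.
\end{equation}

\smallskip\noindent
\textsl{STEP 3: Averaging over the endpoint.} Let $\FF$ be generated by the edges inside $\Lambda_{nr}$. All pairs $(u,v)$ in the definition of $I_x$ lie in $\Lambda_{nr}\times(x+\Lambda_{nr})$, so $J(u-v)=(1+o(1))|x|^{-s}$ uniformly over them and over far $x$. The set of these pairs is determined by the edges inside the two disjoint balls, and these are independent of the edges between the balls. Since $a\mapsto1-e^{-a}$ is concave and vanishes at zero,
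\begin{equation}\label{E:cond}
E(I_x\,|\,\FF)=(1+o(1))\,\wt g_n(x),
\end{equation}
with a deterministic bound on $o(1)$ that is uniform in far $x$. Together with \eqref{E:two} and \eqref{E:gg}, this proves (2).

Given $\FF$, the variables $I_x$ and $I_y$ are independent when $|x-y|>2nr$. So the integral $Y$ of $I_x$ over the far points of $A$ satisfies
\[
E\operatorname{Var}(Y\,|\,\FF)\le C(nr)^dEY\le C(nr)^dV_n=\ell^{2d-\delta d+o(1)}.
\]
The points that are not far have volume $O(\ell^{d-\delta d/2})$. Combining these two bounds with \eqref{E:two}--\eqref{E:cond} proves (1).
\end{proof}

By the Borel--Cantelli lemma, a.s.\ $Z_n\le\ell_n^{d-c/2}$ eventually, also when $A$ varies deterministically with $n$. Take $A$ to be the whole space, and note that $\int(1-e^{-a|x|^{-s}})\dd x\sim\kappa_0a^\rho$ as $a\to\infty$. With $\kappa:=\kappa_0\beta^\rho$, Proposition~\ref{prop-log} then gives
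\begin{equation}\label{E:closed}
V_n\sim\kappa E(W_n^\rho)\qquad\text{and}\qquad N_n\sim\kappa E'(W_n^\rho)\quad\text{a.s.\ on }\{0\in\CC\}.
\end{equation}

\subsection{Concentration of the volume}
For non-negative, non-decreasing sequences $a,b$, put $a_{-1}=b_{-1}:=0$ and
\[
(a\star b)_n:=\sum_{k+l=n-1}(a_k-a_{k-1})b_l=\sum_{k+l\le n-1}(a_k-a_{k-1})(b_l-b_{l-1}).
\]
This operation is symmetric and bilinear, and hence monotone in each argument. It satisfies $(a\star b)_{k+l+1}\ge a_kb_l$. On $\Z^d$ we have $W_n=(N\star N')_n$. Rounding distances up to integers shows that, in both models,
\begin{equation}\label{E:sand}
(N\star N')_n-N_n-N_n'\le W_n\le(N\star N')_{n+1}.
\end{equation}
Define
\[
\Phi_n(a):=\kappa E'\bigl[(N'\star a)_n^\rho\bigr].
\]
This depends only on $a_0,\dots,a_{n-1}$. It is monotone, subadditive and homogeneous of degree $\rho<1$. Call a non-decreasing sequence $b\ge1$ \emph{admissible} if $\log b_n\sim F(n)$ and
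\[
(1-o(1))\Phi_n(b)\le b_n\le(1+o(1))\Phi_{n+1}(b).
\]
By Proposition~\ref{prop-log}, \eqref{E:closed} and \eqref{E:sand}, the sequence $N$ is admissible a.s.\ on $\{0\in\CC\}$.

\begin{lemma}\label{lem-contr}
Let $b$ be admissible. Then $b_{n+1}\sim b_n\sim\Phi_n(b)$. If $a\ge1$ is non-decreasing and $a_n\le(1+o(1))\Phi_{n+1}(a)$, then $\limsup a_n/b_n\le1$.
\end{lemma}

\begin{proof}
For a constant sequence $K$ we have $\Phi_n(K)\le\kappa(KV_n)^\rho=o(b_n)$. If $\limsup a_n/b_n<M$, then $a\le Mb+K$ for some $K$. Therefore, whenever its right-hand side is finite,
\begin{equation}\label{E:ls}
\limsup\Phi_n(a)/b_n\le\bigl(\limsup a_n/b_n\bigr)^\rho.
\end{equation}

For $h\ge1$ let $b^{(h)}_l:=b_{l+h}$. Then $(N'\star b)_{n+h+1}\le(N'\star b^{(h+1)})_n+b_hN'_{n+h}$, and so
\begin{equation}\label{E:shift}
b_{n+h}\le(1+o(1))\Phi_n(b^{(h+1)})+o(b_n).
\end{equation}
Put $M_n(h):=\max\{b_{l+h}/b_l\colon l+h\le n\}$. Then \eqref{E:shift} gives $M_n(h)\le C_hM_n(h+1)^\rho$ for $n>h$, while clearly $M_n(h)\le M_n(1)^h$. Choose $j$ with $\vartheta:=(j+1)\rho^j<1$. Iterating, $M_n(1)\le CM_n(1)^\vartheta$, so $M_n(1)$ is bounded. The numbers $M(h):=\limsup b_{n+h}/b_n$ are thus finite, and \eqref{E:ls}--\eqref{E:shift} give $M(h)\le M(h+1)^\rho$. Hence $M(1)\le M(1)^\vartheta$, i.e., $M(1)=1$. So $b_{n+1}\sim b_n$, and admissibility then gives $b_n\sim\Phi_n(b)$.

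For the last claim, $M_n:=\max_{k\le n}a_k/b_k$ obeys $M_n\le CM_n^\rho$ and is therefore bounded. By \eqref{E:ls}, its finite counterpart $M:=\limsup a_n/b_n$ obeys $M\le M^\rho$, so $M\le1$.
\end{proof}

Write $\chi:=1_{\{0\in\CC\}}$, and let $\chi'$ be the same indicator for the independent copy.

\begin{proposition}\label{prop-conv}
Almost surely, $N_n/V_n\to\chi/\theta$ and $\beta W_n/R_n^s\to\chi\chi'$. Moreover,
\begin{equation}\label{E:conv}
V_n\sim\kappa\,\theta^{2-2\rho}\,(V\star V)_n^\rho.
\end{equation}
\end{proposition}

\begin{proof}
Fix one admissible sequence $b$. By Lemma~\ref{lem-contr}, any two admissible sequences are asymptotically equivalent, so $N_n/b_n\to\chi$ a.s. By \eqref{E:closed}, \eqref{E:sand} and Jensen's inequality, $V_n\le(1+o(1))\Phi_{n+1}(V)$. The same lemma then gives $V\le Cb$.

Let $w:=b\star b$. Then $w_n\ge b_{\lfloor(n-1)/2\rfloor}^2=e^{(1/\rho+o(1))F(n)}$, so $b_n=o(w_n)$. If $a_n/b_n\to z$ and $a_n'/b_n\to z'$, then bounding $a$ between $(z-\epsilon)b-K$ and $(z+\epsilon)b+K$, and similarly for $a'$, shows that
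\begin{equation}\label{E:prod}
(a\star a')_n/w_n\to zz'.
\end{equation}
In particular $w_{n+1}=(b\star b^{(1)})_n+O(b_n)\sim w_n$. Using \eqref{E:sand}, we get $W_n/w_n\to\chi\chi'$ and $(N'\star b)_n/w_n\to\chi'$ a.s. Both ratios have bounded expectations because $V\le Cb$, so their $\rho$-th powers are uniformly integrable. Consequently,
\[
V_n\sim\kappa\theta^2w_n^\rho\qquad\text{and}\qquad b_n\sim\Phi_n(b)\sim\kappa\theta w_n^\rho.
\]
Thus $V_n\sim\theta b_n$ and, by \eqref{E:Rn}, $R_n^s\sim\beta w_n$. Finally, \eqref{E:prod} gives $(V\star V)_n\sim\theta^2w_n$, which yields \eqref{E:conv}.
\end{proof}

Since $R_n=\ell_n^{1+o(1)}$, Proposition~\ref{prop-one}(2) and bounded convergence show that
\begin{equation}\label{E:twopt}
n\to\infty\ \text{ and }\ (R_n/|x|)^s\to y\in(0,\infty)\quad\Longrightarrow\quad P\bigl(D(0,x)\le n\bigr)\to\theta^2(1-e^{-y}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-2}]
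The first claim is part of Proposition~\ref{prop-conv}. It says that the total mass of the measure $\nu_n(A):=R_n^{-d}\vol(B_n\cap R_nA)$ tends to $\theta\kappa_0$, which is the mass of the claimed limit. Now let $A$ be a half-open dyadic cube whose closure avoids $0$. Propositions~\ref{prop-one}(1) and~\ref{prop-conv}, with bounded convergence, give $\nu_n(A)\to\theta\int_A(1-e^{-|x|^{-s}})\dd x$ a.s.\ on $\{0\in\CC\}$. Every open subset of $\R^d\smallsetminus\{0\}$ is a countable disjoint union of such cubes, so weak convergence follows from the Portmanteau theorem.
\end{proof}

\section{Regularity and the limit law}\label{sec4}

In order to turn \eqref{E:twopt} into a limit law, we need to know how $R_n$ changes when $n$ changes by order $n^{1-\alpha}$. The analysis is deterministic and starts from \eqref{E:conv}.

\subsection{Increments of the volume}
First we sharpen Proposition~\ref{prop-log}.

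\begin{lemma}\label{lem-log}
For all $n$, we have $F(n)-C\log(n+2)\le f(n)\le F(n)+C$.
\end{lemma}

\begin{proof}
By \eqref{E:conv},
\begin{equation}\label{E:super}
f(k+l+1)\ge\rho\bigl(f(k)+f(l)\bigr)-C.
\end{equation}
Iterating this with $k=l$ gives $f(n)\le F(n+1)+C$, which implies the upper bound.

For the lower bound, let $e(n):=\hat f(n)-f(n)$, and let $t:=(n-1)/2$ for $n\ge1$. As $f$ is unbounded and sublinear, $t$ lies in an interval on which $\hat f$ is affine and whose endpoints are integers where $e$ vanishes. Let $k$ be the endpoint nearest to $t$. Then $l:=n-1-k$ lies in the same interval and $l<n$. By \eqref{E:super} and \eqref{E:fhat},
\[
f(n)\ge2\rho\hat f(t)-\rho e(l)-C\ge\hat f(n)-\rho e(l)-C\log(n+2).
\]
So $e(n)\le\rho\max_{l<n}e(l)+C\log(n+2)$, and induction gives $e(n)\le C\log(n+2)$. Now use the second bound in \eqref{E:fhat}.
\end{proof}

For $\lambda>0$ and $u\ge0$ define
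\[
F^*(\lambda):=\sup_{u\ge0}\bigl(F(u)-\lambda u\bigr),\qquad G_\lambda(u):=F^*(\lambda)+\lambda u-F(u)\ge0.
\]
The function $G_\lambda$ is convex, and its zero set is a compact subinterval of $(0,\infty)$. The scaling of $F$ gives
\[
F^*(\rho\lambda)=2\rho F^*(\lambda),\qquad G_{\rho\lambda}(2u)=2\rho\,G_\lambda(u),\qquad F'(2u\pm)=\rho F'(u\pm).
\]

\begin{lemma}\label{lem-incr}
Let $j\to\infty$, and let $\lambda$ and the integers $n,h$ depend on $j$ in such a way that
\[
2^{-j}n\to t>0,\qquad\rho^{-j}\lambda\to\mu>0,\qquad G_\lambda(n)=O(1),\qquad h=O(\rho^{-j}).
\]
Let $[u_-,u_+]$ be the zero set of $G_\mu$. Then $f(n+h)-f(n)\ge\rho^jh\zeta-o(1)$, where $\zeta:=F'(u_++)$ if $h\ge0$ and $\zeta:=F'(u_--)$ if $h<0$.
\end{lemma}

\begin{proof}
For a large constant $K$, define
\[
\LL(k):=\bigl\{0\le l<k\colon F(l)+F(k-l)\ge2F(k/2)-K\log k\bigr\}.
\]
Since $2F(k/2)=F(k)/\rho$ and $\rho<1$, there is $c>0$ with $\LL(k)\subset[ck,k)$ for large $k$. By Lemma~\ref{lem-log} and \eqref{E:conv}, $(V\star V)_k\ge k^{-C}e^{2F(k/2)}$. If $K$ is large, the terms with $l\notin\LL(k)$ therefore make up a vanishing fraction of $(V\star V)_k=\sum_l(V_{k-1-l}-V_{k-2-l})V_l$. For $|h|\le ck/2$ this gives
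\[
(V\star V)_{k+h}\ge\sum_{l\in\LL(k)}(V_{k-1-l}-V_{k-2-l})V_{l+h}\ge(1-o(1))(V\star V)_k\min_{l\in\LL(k)}\frac{V_{l+h}}{V_l}.
\]
Hence, by \eqref{E:conv}, uniformly in such $h$ as $k\to\infty$,
\begin{equation}\label{E:step}
f(k+h)-f(k)\ge\rho\min_{l\in\LL(k)}\bigl[f(l+h)-f(l)\bigr]-o(1).
\end{equation}
Also, for $l\in\LL(k)$ and any $\lambda'>0$,
\begin{equation}\label{E:gap}
G_{\lambda'/\rho}(l)\le G_{\lambda'/\rho}(l)+G_{\lambda'/\rho}(k-l)\le\rho^{-1}G_{\lambda'}(k)+K\log k.
\end{equation}

Starting from $k=n$, apply \eqref{E:step} $i:=\lceil2\log\log n/\log(1/\rho)\rceil$ times. This is allowed because all indices met exceed $c^in$, while $h=O(n^{1-\alpha})$. Let $l$ be the last index and put $u:=2^il$. The errors are summed with geometric weights and $\rho^i\log n\to0$, so Lemma~\ref{lem-log} gives
\[
f(n+h)-f(n)\ge\rho^i\bigl[F(l+h)-F(l)\bigr]-o(1)=2^{-i}\bigl[F(u+2^ih)-F(u)\bigr]-o(1).
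\]
Iterating \eqref{E:gap} shows that
\[
G_\lambda(u)=(2\rho)^iG_{\lambda\rho^{-i}}(l)\le C2^i\log n=o(n^\alpha).
\]
Thus $G_{\lambda\rho^{-j}}(2^{-j}u)\to0$, and the distance from $2^{-j}u$ to $[u_-,u_+]$ tends to zero. Since $2^ih=o(n)$, the slope of the chord of $F$ between $u$ and $u+2^ih$ lies between $\rho^j(F'(u_++)-o(1))$ and $\rho^j(F'(u_--)+o(1))$. The claim follows.
\end{proof}

\subsection{Differentiability}
The next lemma says that $f$ cannot follow a tangent line of $F$ for long. Otherwise too many terms would contribute to $V\star V$.

\begin{lemma}\label{lem-block}
There is no sequence of pairs $(k,\lambda)$ with $\lambda\downarrow0$ along which $f(k)\ge F^*(\lambda)+\lambda k-O(1)$ and, with $h:=\lceil1/\lambda\rceil$,
\[
f\bigl(k+(i+1)h\bigr)-f(k+ih)\ge\lambda h-o(1)\quad\text{for each fixed }i\ge0.
\]
\end{lemma}

\begin{proof}
Suppose there is one, and fix $M\in\N$. Far enough along the sequence, for all $i\le M$,
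\[
V_{k+(i+1)h}-V_{k+ih}\ge V_{k+ih}\ge ce^{F^*(\lambda)+\lambda(k+ih)},
\]
with $c$ independent of $M$. For $n:=2k+(M+1)h+1$ this gives
\[
(V\star V)_n\ge\sum_{i=0}^{M-1}\bigl(V_{k+(i+1)h}-V_{k+ih}\bigr)V_{k+(M-i)h}\ge cMe^{2F^*(\lambda)+\lambda n}\ge cMe^{F(n)/\rho}.
\]
By \eqref{E:conv}, $f(n)\ge F(n)+\rho\log M-C$. For large $M$ this contradicts Lemma~\ref{lem-log}.
\end{proof}

\begin{proposition}\label{prop-C1}
The function $F$ is continuously differentiable on $(0,\infty)$. For each $M<\infty$,
\begin{equation}\label{E:lin}
\max_{|h|\le Mn^{1-\alpha}}\bigl|f(n+h)-f(n)-hF'(n)\bigr|\ \underset{n\to\infty}\longrightarrow\ 0.
\end{equation}
Moreover, $F(n)-f(n)\to\infty$.
\end{proposition}

\begin{proof}
Suppose that $F'(t+)<\mu<F'(t-)$ for some $t>0$. Put $\lambda:=\rho^j\mu$ and
\[
H_j:=\max_{n\ge0}\bigl(f(n)-\lambda n\bigr)-F^*(\lambda).
\]
We claim that $H_j$ is bounded below. Lemma~\ref{lem-log} gives $-Cj\le H_j\le C$ for $j\ge1$. The corner at $t$ and scaling give $G_\lambda(n)\ge c\lambda|n-2^jt|$. So
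\[
V_ne^{-\lambda n-F^*(\lambda)}\le\min\bigl\{e^{H_j},\,Ce^{-c\lambda|n-2^jt|}\bigr\},
\]
and, for large $j$,
\[
\sum_k(V_k-V_{k-1})e^{-\lambda k}\le\lambda\sum_kV_ke^{-\lambda k}\le C(1+|H_j|)e^{F^*(\lambda)+H_j}.
\]
Bounding the other factor in $V\star V$ by $V_l\le e^{\lambda l+F^*(\lambda)+H_j}$, we obtain
\[
(V\star V)_n\le C(1+|H_j|)e^{\lambda n+2F^*(\lambda)+2H_j}.
\]
For large $j$, the maximum defining $H_{j+1}$ is not attained at $n=0$. Hence \eqref{E:conv} yields
\[
H_{j+1}\le2\rho H_j+\rho\log(1+|H_j|)+C.
\]
As $2\rho>1$, a sufficiently negative value of $H_j$ at some large $j$ would force $H_j\to-\infty$ exponentially fast. This is ruled out by $H_j\ge-Cj$, and the claim is proved.

Let $k$ attain the maximum in $H_j$. Then $G_\lambda(k)=O(1)$ by Lemma~\ref{lem-log}, so $k=2^jt+O(\rho^{-j})$. Put $\lambda':=\rho^jF'(t+)$. The lines $u\mapsto F^*(\lambda)+\lambda u$ and $u\mapsto F^*(\lambda')+\lambda'u$ both touch $F$ at $2^jt$, so they differ by $O(1)$ at $k$. Thus $f(k)\ge F^*(\lambda')+\lambda'k-O(1)$. The zero set of $G_\mu$ is $\{t\}$, and so Lemma~\ref{lem-incr} shows that the pairs $(k,\lambda')$ form a sequence forbidden by Lemma~\ref{lem-block}. Therefore $F$ is differentiable and, being concave, continuously differentiable.

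It suffices to check \eqref{E:lin} along sequences with $2^{-j}n\to t\in[1,2]$. Apply Lemma~\ref{lem-incr} with $\lambda:=F'(n)$, noting that now $F'(u_\pm)=\mu$. This gives $f(n+h)-f(n)\ge hF'(n)-o(1)$. The opposite bound follows on replacing $(n,h)$ by $(n+h,-h)$.

Finally, if $F(k)-f(k)$ stayed bounded along a sequence $k\to\infty$, then by \eqref{E:lin} the pairs $(k,F'(k))$ would contradict Lemma~\ref{lem-block}.
\end{proof}

\subsection{Proof of the main theorem}
All that is left is to invert the relation between $n$ and $R_n$.

\begin{proof}[Proof of Theorem~\ref{thm-1}]
Define $L(r):=F^{-1}(d\log r)$, $\phi(r):=L(r)(\log r)^{-\Delta}$ and $m(r):=\min\{n\in\N\colon R_n\ge r\}$. By Proposition~\ref{prop-C1}, $L$ is continuously differentiable and $\sigma(r)=d/F'(L(r))$. The scaling of $F$ gives $L(r^\gamma)=L(r)/2$ and $\sigma(r^\gamma)=\rho\sigma(r)$. Since $\gamma^\Delta=1/2$, $\gamma^{\Delta-1}=\rho$ and $F$ is concave, (1) follows.

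For large $n$, the quantity $d\log R_n-f(n)$ is constant. So \eqref{E:lin} gives $R_{n+1}\sim R_n$, and hence $R_{m(r)}\sim r$. Writing $m=m(r)$ and $L=L(r)$, we get
\[
F(m)-F(L)=F(m)-f(m)+O(1).
\]
The right-hand side tends to infinity by Proposition~\ref{prop-C1}, and it is $O(\log m)=O(\log\log r)$ by Lemma~\ref{lem-log}. In particular $m\sim L$, so $F'\sim d/\sigma(r)$ uniformly between $L$ and $m$. The Mean Value Theorem now gives (2).

For (3), note that $\sigma(r)\asymp m^{1-\alpha}\to\infty$. If $n$ is an integer within distance one of $m+t\sigma(r)$, then \eqref{E:lin} shows that $R_n\sim e^tr$. By \eqref{E:twopt},
\[
P\bigl(D(0,x)\le m+t\sigma(r)\bigr)\to\theta^2\bigl(1-\exp\{-(e^t/a)^s\}\bigr).
\]
On $\Z^d$ we have $P(0,x\in\CC)\to\theta^2$ by mixing, while the probability that $x$ belongs to a finite cluster containing $0$ tends to zero. This proves \eqref{E:gumbel}.

For (4), mark the dependence on $\beta$ by a subscript and fix $\beta_0$ with $\theta>0$. It suffices to show that $\beta\mapsto F_\beta(t)$ is continuous at $\beta_0$ for each $t>0$. In the monotone coupling, $B_n$ is a.s.\ the same for all $\beta$ close enough to $\beta_0$. So $f_\beta(n)$ is continuous in $\beta$ by dominated convergence. Also $f_\beta(n)\le f_{\beta_0+1}(n)=o(n)$ for $\beta\le\beta_0+1$. A line of positive slope that lies strictly above $f_{\beta_0}$ thus lies above $f_\beta$ for all $\beta$ near $\beta_0$, which makes $\hat f_\beta(u)$ upper semicontinuous in $\beta$. By \eqref{E:fhat},
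\[
\limsup_{\beta\to\beta_0}F_\beta(t)\le\gamma^j\hat f_{\beta_0}(2^jt)+C\gamma^j\log(2^jt+2)\ \underset{j\to\infty}\longrightarrow\ F_{\beta_0}(t).
\]
For the converse, fix a small $\epsilon>0$ and define $\mathcal E_n(\epsilon)$ using $F_{\beta_0}$. Lemma~\ref{lem-dense} and Proposition~\ref{prop-log} give $\liminf_nP_{\beta_0}(\mathcal E_n(\epsilon))\ge\theta$. This event depends only on the edges in a bounded set, so its probability is continuous in $\beta$. For every large $n$, Corollary~\ref{cor-crit} thus shows that
\[
\liminf_{\beta\to\beta_0}F_\beta(n+1)\ge(1-\epsilon)F_{\beta_0}(n)-K,
\]
with $K$ independent of $n$. Take $n+1:=\lfloor2^jt\rfloor$, multiply by $\gamma^j$, and let $j\to\infty$ and then $\epsilon\downarrow0$. This gives $\liminf_{\beta\to\beta_0}F_\beta(t)\ge F_{\beta_0}(t)$.
\end{proof}

\end{document}
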